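\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[UKenglish]{babel}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheo}{Theorem}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{ques*}{Question}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem*{plan*}{Organisation of the article}
\newtheorem*{convnota*}{Conventions \& notations}
\numberwithin{equation}{subsection}
\renewcommand{\labelenumi}{\roman{enumi})}

\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
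\newcommand{\mg}{\mathfrak{m}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\KM}{\mathrm{K}^{\mathrm{M}}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}

\title{\textbf{Period and index in the Galois cohomology\\
of Henselian fields of mixed characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let \(K\) be a Henselian discretely valued field of characteristic \(0\) whose
residue field has odd characteristic \(p\) and \(p\)-rank \(n\). We solve the
period-index problem at \(p\) for these fields in every cohomological degree
\(2\leq q\leq n+2\): the index of a \(p\)-primary class divides the
\((n+3-q)\)-th power of its period, and this exponent is optimal. We extend the
bound to all Henselian valuations of rank one and mixed characteristic, with no
hypothesis on the defect. For \(p=2\) and \(q\geq 3\), we determine the optimal
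exponent up to one. The main tool is a lemma of Bass-Tate type for the subrings
of a valuation ring which contain the \(p\)-th powers modulo \(p\).
\end{abstract}

\noindent{\small\textbf{Mathematics Subject Classification (2020)} ---
Primary: 12G05; Secondary: 11S25, 12J20, 16K50, 19D45.}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Fix a prime number \(p\). For a field \(K\) of characteristic \(0\) and an integer
\(q\geq 2\), we set
\[
  \HH^q(K)=\HH^q(K,\Q_p/\Z_p(q-1)).
\]
Thus \(\HH^2(K)\) is the \(p\)-primary part of the Brauer group of \(K\). The
\emph{period} \(\per(\alpha)\) of a class \(\alpha\in\HH^q(K)\) is its order. Its
\emph{index} \(\ind(\alpha)\) is the greatest common divisor of the degrees of the
finite extensions of \(K\) over which it vanishes. The period-index problem for a
family of fields asks for the least \(r\) such that \(\ind(\alpha)\) divides
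\(\per(\alpha)^r\) for all classes over all fields of the family. It is classical
for \(q=2\). In higher degree it has been studied by Krashen~\cite{Krashen}, and,
for complete discretely valued fields and function fields of curves over them, by
Gosavi~\cite{Gosavi} and by Harbater, Hartmann and Krashen~\cite{HHK}, under the
assumption that \(p\) is invertible in the residue field.

We are concerned with the opposite case. Let \(K\) be a Henselian discretely
valued field of characteristic \(0\), whose residue field \(k\) has characteristic
\(p\) and finite \(p\)-rank \(n\), that is \([k:k^p]=p^n\). By work of
Kato~\cite{Kato}, the group \(\HH^q(K)\) vanishes for \(q>n+2\).

\begin{ques*}
For \(2\leq q\leq n+2\), what is the optimal period-index exponent in degree \(q\)
for these fields, as a function of \(n\) and \(q\)? What replaces \(n\) when the
valuation is not discrete?
\end{ques*}

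For odd \(p\), the first part of the question has the following answer.

\begin{maintheo}\label{theo:A}
Assume \(p\) is odd, and let \(2\leq q\leq n+2\).
\begin{enumerate}
\item Let \(\pi\) be a uniformiser of \(K\), and let \(t_1,\dots,t_n\) be lifts of
a \(p\)-basis of \(k\). Every class in \(\HH^q(K)\) of period dividing \(p^m\)
vanishes over
\[
  K\bigl(\pi^{1/p^m},t_{q-1}^{1/p^m},\dots,t_n^{1/p^m}\bigr).
\]
In particular, \(\ind(\alpha)\) divides \(\per(\alpha)^{n+3-q}\) for all
\(\alpha\in\HH^q(K)\).
\item For each \(n\) and \(q\) as above, there exist such a field \(K\) and a class
in \(\HH^q(K)\) of period \(p\) and index \(p^{n+3-q}\).
\end{enumerate}
\end{maintheo}

The closest earlier results known to us concern the Brauer group. Parimala and
Suresh~\cite{PS} obtained the exponent \(2n\) for \(n\geq1\), by extracting roots of
a uniformiser and of lifts of a \(p\)-basis. Bhaskhar and Haase~\cite{BH} obtained
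the exponent \(n+1\) for \(n\leq 3\), constructed algebras of period \(p\) and index
\(p^{n+1}\) for every \(n\), and conjectured that the Brauer \(p\)-dimension always
lies between \(n\) and \(n+1\). The lower bound was proved by
Chipchakov~\cite{Chipchakov}. For \(q=2\), Theorem~\ref{theo:A} is the conjectured
upper bound for odd \(p\). We claim no priority for that case, in which our proof
amounts to a standard computation with units (Lemma~\ref{lemm:units}). The
contribution of this article lies in the higher degrees, where the exponent drops
by one each time the degree increases by one, and in the following extension to
non-discrete valuations.

Let now \(K\) be any Henselian valued field of rank one, of characteristic \(0\) and
residue characteristic \(p\). We denote by \(d(K)\in\N\cup\{\infty\}\) the least
\(d\) such that, for every finite extension \(L/K\), every finitely generated
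submodule of
\[
  \Omega_{\OO_L/\OO_K}/p\,\Omega_{\OO_L/\OO_K}
\]
can be generated by \(d\) elements. In the discrete case, \(d(K)\leq n+1\). The
number \(d(K)\) may be thought of as counting the directions in which \(K\) fails
to be deeply ramified, in the sense of Coates and Greenberg~\cite{CG} and of Gabber
and Ramero~\cite[\S6.6]{GR}.

\begin{maintheo}\label{theo:B}
Assume \(p\) is odd. Let \(K\) be a Henselian valued field of rank one, of
characteristic \(0\) and residue characteristic \(p\), with \(d(K)\) finite. For all
\(q\geq 2\) and all \(\alpha\in\HH^q(K)\), the index of \(\alpha\) divides
\[
  \per(\alpha)^{\max(0,\,d(K)+2-q)}.
\]
\end{maintheo}

No assumption is made on the defect of the extensions of \(K\). For instance,
Theorem~\ref{theo:B} applies to the completed residue field of every point of the
Berkovich analytification of a variety over \(\mathbf{C}_p\), and \(d(K)\) is then at
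most the dimension of the variety (Corollary~\ref{coro:berkovich}).

For \(p=2\), our results fall short of a complete answer. In degree \(q\geq 3\), we
prove the bounds of Theorems~\ref{theo:A} and~\ref{theo:B} with the exponent
increased by one, and the lower bound of Theorem~\ref{theo:A} still holds. In degree
\(2\), our method gives no upper bound.

Here is the idea of the proof. By the norm residue theorem, it suffices to split
symbols. Over the field of Theorem~\ref{theo:A} with \(m=1\), each unit of \(K\) is
congruent modulo \(p\) to a polynomial in \(t_1,\dots,t_{q-2}\) whose coefficients
are \(p\)-th powers. In characteristic \(p\), such polynomials would form a subfield.
In mixed characteristic, they form a local ring \(R_{q-2}\), which is the top of a
tower
\[
  R_0\subset R_1\subset\dots\subset R_{q-2},\qquad R_j=R_{j-1}[t_j].
\]
We show that an argument of Bass and Tate~\cite{BT} for field extensions of prime
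degree can be made to work for these rings. After an extension of degree prime to
\(p\), all the entries of a symbol but one can be moved one step down the tower. A
symbol of length \(q\) thus becomes a sum of symbols having two entries in
\(R_0^\times\). These entries are \(p\)-th powers modulo \(p\), and such a symbol
vanishes because \(2>p/(p-1)\). To treat a general valuation, we pass to an
ultrapower and discard the infinitesimal values, a device which we borrow from
Jahnke and Kartas~\cite{JK}. The value group becomes \(p\)-divisible, and we bound
the \(p\)-rank of the new residue field by \(d(K)\).

\begin{plan*}
Section~\ref{sec:recall} collects known facts on indices and symbols.
Section~\ref{sec:rings} introduces the rings \(R_j\) and proves the vanishing
theorem for their symbols. Section~\ref{sec:main} deduces the upper bounds, first
for discrete valuations and then in general, and ends with the examples showing
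optimality.
\end{plan*}

\begin{convnota*}
For a valued field \(F\), we write \(\OO_F\), \(\mg_F\) and \(k_F\) for the valuation
ring, its maximal ideal and the residue field, and \(\bar x\) for the residue class
of \(x\in\OO_F\). Valuations have arbitrary rank unless stated otherwise.
\emph{Mixed characteristic} means that \(F\) has characteristic \(0\) and \(k_F\) has
characteristic \(p\). An algebraic extension of a Henselian field carries the unique
extension of the valuation.

For a finite family \(u=(u_1,\dots,u_m)\), the notation \(u^I\) stands for the
monomials \(u_1^{i_1}\cdots u_m^{i_m}\) with \(0\leq i_j<p\). The Milnor
\(K\)-groups of \(F\) are denoted by \(\KM_q(F)\) and written additively. In order to
treat all primes together, we set
\[
  c=2\ \text{ if \(p\) is odd},\qquad c=3\ \text{ if } p=2.
\]
\end{convnota*}

\section{Galois cohomology and symbols}\label{sec:recall}

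Nothing in this section is new.

\subsection{The index}

A field is \emph{\(p\)-special} if the degree of each of its finite extensions is a
power of \(p\). Over such a field, every polynomial of degree less than \(p\) is a
product of linear factors, and every polynomial of degree prime to \(p\) has a root.
Algebraic extensions of \(p\)-special fields are \(p\)-special. The residue field of
a \(p\)-special Henselian field is infinite, since otherwise there would be
unramified extensions of every degree.

A \emph{\(p\)-special closure} of a field \(K\) of characteristic \(0\) is the fixed
field \(K'\) of a pro-\(p\) Sylow subgroup of its absolute Galois group. Equivalently,
it is a \(p\)-special field which is a union of finite extensions of \(K\) of degree
prime to \(p\).

\begin{lemm}\label{lemm:index}
Let \(M\) be a \(p\)-primary torsion Galois module over \(K\), let \(q\geq 1\), and
let \(\alpha\in\HH^q(K,M)\). The restriction \(\HH^q(K,M)\to\HH^q(K',M)\) is
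injective, \(\ind(\alpha)\) is a power of \(p\), and \(\ind(\alpha)\) divides
\(\ind(\alpha_{K'})\).
\end{lemm}

\begin{proof}
Injectivity follows from restriction and corestriction. For a prime \(\ell\neq p\),
the class \(\alpha\) vanishes on a pro-\(\ell\) Sylow subgroup, hence over a finite
extension of degree prime to \(\ell\). So its index is a power of \(p\). Finally, a
splitting field of \(\alpha_{K'}\) of degree \(N\) over \(K'\) descends to a splitting
field of degree \(N\) over a finite subextension of \(K'/K\).
\end{proof}

\subsection{The norm residue theorem}

\begin{theo}[Rost \& Voevodsky~\cite{Voevodsky}]\label{theo:BK}
For every field \(F\) of characteristic \(0\) and all \(q,m\geq 1\), the Galois symbol
\(\KM_q(F)/p^m\to\HH^q(F,\mu_{p^m}^{\otimes q})\) is an isomorphism.
\end{theo}

A \(p\)-special field \(F\) of characteristic \(0\) contains \(\mu_p\). The choice of a
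primitive \(p\)-th root of unity then identifies \(\KM_q(E)/p\) with
\(\HH^q(E,\Z/p)\), functorially in the extension \(E\) of \(F\).

By the long exact sequence of multiplication by \(p^m\), the image of
\begin{equation}\label{eq:torsion}
  \HH^q(F,\mu_{p^m}^{\otimes(q-1)})\longrightarrow\HH^q(F)
\end{equation}
is the \(p^m\)-torsion subgroup. Theorem~\ref{theo:BK} shows that
\(\HH^{q-1}(F,\Q_p/\Z_p(q-1))\) is divisible, so the map~\eqref{eq:torsion} is also
injective.

\subsection{Symbols of principal units}

The following computation is well known, compare~\cite[\S4]{BK}.

\begin{lemm}\label{lemm:units}
Let \(F\) be a Henselian valued field of mixed characteristic. If
\(b_1,\dots,b_c\in1+p\OO_F\), then \(\{b_1,\dots,b_c\}=0\) in \(\KM_c(F)/p\).
\end{lemm}

\begin{proof}
Let \(x,y\in\mg_F\) be non-zero, and set \(z=xy/(1-x)\). We have
\(1-x(1-y)=(1-x)(1+z)\). Expanding the Steinberg relation
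\(\{1-x(1-y),x(1-y)\}=0\), we obtain
\[
  \{1-x,1-y\}=-\{1+z,x(1-y)\}.
\]
We may assume that no \(b_i\) equals \(1\). After \(c-1\) applications of this
identity, \(\{b_1,\dots,b_c\}\) is, up to sign, a symbol with an entry in
\(1+p^c\OO_F\). By the definition of \(c\), there exists \(g\in\Z[X]\) such that
\[
  (1+p^{c-1}X)^p=1+p^c\bigl(X+p\,g(X)\bigr).
\]
Hence every element of \(1+p^c\OO_F\) is a \(p\)-th power, by Hensel's lemma.
\end{proof}

\subsection{Tame classes}

The result of this subsection is only used for the lower bound. For a field \(E\) and
\(q\geq1\), Kato's group \(\HH^q_p(E)\) is \(\HH^q(E,\mu_p^{\otimes(q-1)})\) if \(E\)
has characteristic \(0\), and \(\HH^1(E,\Omega^{q-1}_{\log})\) if \(E\) has
characteristic \(p\). We put \(\HH^0_p(E)=0\) in characteristic \(p\). In both cases,
\(\HH^1_p(E)=\HH^1(E,\Z/p)\), and there are products
\(\HH^q_p(E)\times\KM_j(E)\to\HH^{q+j}_p(E)\).

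\begin{theo}[{Kato~\cite[Theorem~3]{Kato}}]\label{theo:Kato}
Let \(E\) be a complete discretely valued field with uniformiser \(\varpi\) and
residue field of characteristic \(p\). There are homomorphisms
\(i\colon\HH^q_p(k_E)\to\HH^q_p(E)\) sending
\(\chi\cdot\{\bar a_1,\dots,\bar a_{q-1}\}\) to \(\chi\cdot\{a_1,\dots,a_{q-1}\}\),
where \(\chi\in\HH^1(k_E,\Z/p)\) and \(a_j\in\OO_E^\times\). The map
\[
  \HH^q_p(k_E)\oplus\HH^{q-1}_p(k_E)\longrightarrow\HH^q_p(E),\qquad
  (x,y)\longmapsto i(x)+i(y)\cdot\{\varpi\}
\]
is injective.
\end{theo}

\section{Subrings containing the \texorpdfstring{\(p\)}{p}-th powers}\label{sec:rings}

Throughout this section, \(F\) is a \(p\)-special Henselian valued field of mixed
characteristic and arbitrary rank. We fix \(s\geq 0\) and elements
\(t_1,\dots,t_s\in\OO_F\) whose residue classes are \(p\)-independent in \(k_F\).

\subsection{The tower of local rings}

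\begin{defi}\label{defi:R}
We set
\[
  R_0=\{x^p+py : x,y\in\OO_F\},\qquad R_j=R_0[t_1,\dots,t_j]\quad(1\leq j\leq s).
\]
\end{defi}

The set \(R_0\) is a subring of \(\OO_F\), because it is the preimage of the image of
the Frobenius endomorphism of \(\OO_F/p\). The ring \(\OO_F\) is integral over each
\(R_j\). Therefore \(R_j\) is local, and \(R_j^\times=R_j\cap\OO_F^\times\). The
residue field of \(R_j\) is the infinite field
\[
  k_j=k_F^p(\bar t_1,\dots,\bar t_j),
\]
and \([k_j:k_{j-1}]=p\) for \(j\geq1\). We also have
\begin{equation}\label{eq:R0}
  R_0^\times=(\OO_F^\times)^p\cdot(1+p\OO_F).
\end{equation}

\begin{lemm}\label{lemm:roots}
Let \(f\in R_j[T]\) be monic of degree less than \(p\), with separable reduction
\(\bar f\in k_j[T]\). Then \(f\) is a product of monic linear factors in \(R_j[T]\).
\end{lemm}

\begin{proof}
As \(F\) is \(p\)-special, all the roots of \(f\) lie in \(F\), hence in \(\OO_F\). Let
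\(x\) be one of them. Since \(x^p\in R_j\), the ring \(R_j[x]\otimes_{R_j}k_j\) is a
quotient of
\[
  k_j[T]/(\bar f,\;T^p-\bar x^p).
\]
The greatest common divisor of these two polynomials may be computed over \(k_F\). It
has degree one, because \(\bar f\) is separable and vanishes at \(\bar x\). By
Nakayama's lemma, the finite \(R_j\)-module \(R_j[x]\) is generated by \(1\), that is
\(x\in R_j\).
\end{proof}

\subsection{A moving lemma}

\begin{lemm}\label{lemm:moving}
Let \(1\leq j\leq s\), and let \(\Sigma\) be a finite subset of \(k_{j-1}\). The group
\(R_j^\times\) is generated by \(R_{j-1}^\times\) and the elements \(t_j-x\), where
\(x\in R_{j-1}\) and \(\bar x\notin\Sigma\).
\end{lemm}

\begin{proof}
The elements \(t_j-x\) are units, since \(\bar t_j\notin k_{j-1}\). Each element of
\(k_j\) is uniquely of the form \(\varphi(\bar t_j)\), with \(\varphi\in k_{j-1}[T]\) of
degree at most \(p-1\). We call it \emph{general} if \(\varphi\) has degree exactly
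\(p-1\), is separable, and has no root in \(\Sigma\). The general elements form a
non-empty Zariski open subset of the \(k_{j-1}\)-vector space \(k_j\).

Let \(h\in R_j\) have general residue class. As \(t_j^p\in R_{j-1}\), we can write
\(h=f(t_j)\), with \(f\in R_{j-1}[T]\) of degree at most \(p-1\). The leading
coefficient \(\lambda\) of \(f\) is a unit, and Lemma~\ref{lemm:roots} applied to
\(f/\lambda\) gives
\[
  h=\lambda\prod_{i=1}^{p-1}(t_j-x_i),\qquad x_i\in R_{j-1},\quad\bar x_i\notin\Sigma.
\]

Now let \(a\in R_j^\times\) be arbitrary. Multiplication by \(\bar a\) is a
\(k_{j-1}\)-linear automorphism of \(k_j\). Since \(k_{j-1}\) is infinite, two
non-empty Zariski open subsets of \(k_j\) meet. So there exists \(h\in R_j^\times\)
such that both \(\bar h\) and \(\bar a\bar h\) are general, and we write \(a=(ah)/h\).
\end{proof}

\subsection{Vanishing of symbols}

The next proposition is the analogue, for \(R_{j-1}\subset R_j\), of a lemma of Bass
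and Tate on extensions of prime degree of \(p\)-special fields~\cite[I, \S5]{BT}. In
characteristic \(p\), towers of subfields attached to a \(p\)-basis are likewise used
to decompose symbols in Kato's work on logarithmic forms~\cite[\S1]{Kato}.

\begin{prop}\label{prop:BT}
Let \(1\leq j\leq s\) and \(q\geq 1\). In \(\KM_q(F)\), every symbol with entries in
\(R_j^\times\) is a \(\Z\)-linear combination of symbols
\[
  \{b_1,\dots,b_{q-1},a\},\qquad b_1,\dots,b_{q-1}\in R_{j-1}^\times,\quad a\in R_j^\times.
\]
\end{prop}

\begin{proof}
Consider first a symbol \(\{a,b\}\) of length \(2\). By bilinearity, antisymmetry and
Lemma~\ref{lemm:moving} with \(\Sigma=\emptyset\), we may assume that \(a=t_j-x\) with
\(x\in R_{j-1}\). By the same lemma with \(\Sigma=\{\bar x\}\), we may then assume that
\(b=t_j-y\), with \(y\in R_{j-1}\) and \(\bar y\neq\bar x\). The element
\(\lambda=a-b=y-x\) belongs to \(R_{j-1}^\times\). The Steinberg relation
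\(\{a/\lambda,-b/\lambda\}=0\) and the relation \(\{\lambda,-\lambda\}=0\) give
\[
  \{a,b\}=\{\lambda,b\}-\{-\lambda,a\},
\]
which has the required form.

In general, whenever two entries of a symbol lie outside \(R_{j-1}^\times\), the case
of length \(2\) rewrites it as a combination of symbols with fewer such entries. We
conclude by induction on the number of these entries.
\end{proof}

\begin{theo}\label{theo:vanishing}
If \(q\geq s+c\), then every symbol of length \(q\) with entries in
\((F^\times)^p\cdot R_s^\times\) vanishes in \(\KM_q(F)/p\).
\end{theo}

\begin{proof}
We may assume that the entries lie in \(R_s^\times\). We apply
Proposition~\ref{prop:BT} with \(j=s\) to the symbol, then with \(j=s-1\) to the first
\(q-1\) entries of each resulting symbol, and so on. After \(s\) steps, we obtain a
combination of symbols whose first \(q-s\geq c\) entries lie in \(R_0^\times\). They
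vanish modulo \(p\) by~\eqref{eq:R0} and Lemma~\ref{lemm:units}.
\end{proof}

\section{Period and index}\label{sec:main}

\subsection{Discrete valuations}

Let \(K\) be a Henselian discretely valued field of mixed characteristic, with
uniformiser \(\pi\). Let \(t_1,\dots,t_n\in\OO_K\) lift a \(p\)-basis of \(k_K\). We fix
an integer \(q\) with \(c\leq q\leq n+c\), and we put \(s=q-c\). After choosing
compatible systems of roots, we set
\[
  K_m=K\bigl(\pi^{1/p^m},t_{s+1}^{1/p^m},\dots,t_n^{1/p^m}\bigr).
\]
The ramification index of \(K_m/K\) is at least \(p^m\), and its residue degree is at
least \(p^{m(n-s)}\). Both are therefore equalities, and
\[
  [K_m:K]=p^{m(n+1+c-q)}.
\]
Moreover, \(\pi^{1/p^m}\) is a uniformiser of \(K_m\), and the elements
\(t_1,\dots,t_s,t_{s+1}^{1/p^m},\dots,t_n^{1/p^m}\) lift a \(p\)-basis of its residue
field.

Let \(K'\) be a \(p\)-special closure of \(K\), and let \(K'_m=K'K_m\). The fields \(K'\)
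and \(K_m\) are linearly disjoint over \(K\) for degree reasons, so \(K'_m\) is a
\(p\)-special closure of \(K_m\).

\begin{lemm}\label{lemm:step}
For every \(m\geq0\), the restriction \(\HH^q(K'_m,\Z/p)\to\HH^q(K'_{m+1},\Z/p)\) is
zero.
\end{lemm}

\begin{proof}
Replacing \(K\) with \(K_m\), we may assume that \(m=0\). Let \(F=K'_1\). Its residue
field is separable algebraic over that of \(K_1\), so \(\bar t_1,\dots,\bar t_s\) are
\(p\)-independent in \(k_F\). Let \(R_s\subset\OO_F\) be the ring of
Definition~\ref{defi:R}. It contains all the \(t_i\), because those with \(i>s\) are
\(p\)-th powers in \(\OO_F\). By Theorems~\ref{theo:BK} and~\ref{theo:vanishing}, it is
enough to show that
\[
  E^\times\subset(F^\times)^p\cdot R_s^\times
\]
for every finite subextension \(E\) of \(K'/K\).

The degree of \(E/K\) is prime to \(p\). Hence \(\bar t_1,\dots,\bar t_n\) is a
\(p\)-basis of \(k_E\), and each \(a\in E^\times\) can be written
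\[
  a=\pi^ib^pu=(\pi^{i/p}b)^p\,u,\qquad i\in\Z,\quad b\in E^\times,\quad u\in\OO_E^\times.
\]
It thus remains to prove that \(\OO_E\subset R_s\). Assume that \(a\) is integral, so
that \(\pi^{i/p}b\in\OO_F\). Choose \(x_I\in\OO_E\) such that
\(u\equiv\sum_Ix_I^pt^I\) modulo \(\mg_E\). The element
\[
  a'=\pi^ib^p\sum_Ix_I^pt^I
\]
belongs to \(\OO_E\cap R_s\), and \(a-a'\) has larger valuation than \(a\). The
valuation of \(E\) being discrete, finitely many repetitions leave a remainder in
\(p\OO_E\subset R_0\). So \(a\in R_s\).
\end{proof}

\begin{theo}\label{theo:discrete}
Let \(M\) be a Galois module over \(K\) of order \(p^m\). The restriction
\(\HH^q(K,M)\to\HH^q(K_m,M)\) is zero. In particular, every class in \(\HH^q(K)\) of
period dividing \(p^m\) vanishes over \(K_m\), and
\[
  \ind(\alpha)\mid\per(\alpha)^{n+1+c-q}\qquad\text{for all }\alpha\in\HH^q(K).
\]
\end{theo}

\begin{proof}
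The absolute Galois group of \(K'\) is a pro-\(p\) group. Over \(K'\), there is
therefore a filtration \(M=M_0\supset M_1\supset\dots\supset M_m=0\) by submodules with
successive quotients \(\Z/p\). By Lemma~\ref{lemm:step}, the restriction to
\(K'_{i+1}\) of a class in \(\HH^q(K'_i,M_i)\) comes from \(\HH^q(K'_{i+1},M_{i+1})\).
Hence every class in \(\HH^q(K,M)\) vanishes over \(K'_m\), and so over \(K_m\) by
Lemma~\ref{lemm:index}. For the last assertions, take
\(M=\mu_{p^m}^{\otimes(q-1)}\) and use~\eqref{eq:torsion}.
\end{proof}

For odd \(p\), this is part i) of Theorem~\ref{theo:A}.

\subsection{Modules of differentials}

In this subsection and the next two, \(K\) is a Henselian valued field of rank one and
mixed characteristic. Its valuation \(v\) takes values in \(\R\cup\{\infty\}\) and is
normalised by \(v(p)=1\).

\begin{defi}
A module over a valuation ring has \emph{width at most \(d\)} if each of its finitely
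generated submodules can be generated by \(d\) elements. The number \(d(K)\) is the
least \(d\in\N\cup\{\infty\}\) such that \(\Omega_{\OO_L/\OO_K}/p\) has width at most
\(d\) for every finite extension \(L/K\).
\end{defi}

A bound on the width passes to quotients. Finitely generated torsion-free modules over
a valuation ring are free, so a torsion-free module of rank \(d\) has width at most
\(d\). The same then holds for any module generated by \(d\) elements.

\begin{lemm}\label{lemm:width}\
\begin{enumerate}
\item If \(E\) is an algebraic extension of \(K\), then \(d(E)\leq d(K)\).
\item If \(v\) is discrete and \([k_K:k_K^p]=p^n\), then \(d(K)\leq n+1\).
\item If \(K\) has a dense subfield which is of transcendence degree \(d\) over an
algebraically closed subfield \(C\), then \(d(K)\leq d\).
\end{enumerate}
\end{lemm}

\begin{proof}
Let \(L/E\) be finite. A finitely generated submodule of \(\Omega_{\OO_L/\OO_E}/p\) is
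contained in the \(\OO_L\)-span of the image of a finitely generated submodule of
\(\Omega_{\OO_{L_0}/\OO_K}/p\), for some finite subextension \(L_0\) of \(L/K\). This
span is generated by \(d(K)\) elements, which proves i).

For ii), let \(L/K\) be finite. Its residue field has \(p\)-rank \(n\). The ring
\(\OO_L/p\) is generated over its subring of \(p\)-th powers by a uniformiser and by
lifts of a \(p\)-basis. Their \(n+1\) differentials generate
\(\Omega_{\OO_L/\OO_K}/p\).

For iii), let \(L/K\) be finite. By Krasner's lemma, \(L\) has a dense subfield \(L_0\)
of transcendence degree \(d\) over \(C\). We have \(\OO_{L_0}/p=\OO_L/p\), so
\(\Omega_{\OO_L/\OO_K}/p\) is a quotient of \(\Omega_{\OO_{L_0}/\OO_C}\). The latter
module has rank \(d\). It is torsion-free, as is the module of differentials of any
extension of valuation rings whose base has an algebraically closed field of
fractions~\cite[Theorem~6.5.20]{GR}.
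\end{proof}

\subsection{Ultrapowers}\label{subsec:ultra}

We assume in this subsection that \(K\) is \(p\)-special and that \(d(K)\) is finite.
The group \(v(K^\times)\) is then divisible by every prime other than \(p\), so it is
dense in \(\R\).

Let \(\UU\) be a non-principal ultrafilter on the set of positive integers, and let
\(K^*\) be the corresponding ultrapower of the valued field \(K\). It is
\(\aleph_1\)-saturated. By {\L}o\'s's theorem, it is Henselian and \(p\)-special. For
\(x=(x_i)\in K^*\), we set
\[
  w(x)=\lim_{\UU}v(x_i)\in[-\infty,+\infty],\qquad
  V=\{x\in K^* : w(x)\geq 0\}.
\]
The ring \(V\) contains the ultrapower of \(\OO_K\). It is therefore a Henselian
valuation ring of \(K^*\), with maximal ideal \(\{w>0\}\). Its residue field \(\kappa\)
has characteristic \(p\), and \(pV=\{w\geq1\}\).

If \(x_i\in K^\times\), there exists \(y_i\in K^\times\) with
\(|v(x_i)-p\,v(y_i)|<1/i\). Consequently,
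\begin{equation}\label{eq:divisible}
  (K^*)^\times=\bigl((K^*)^\times\bigr)^p\cdot V^\times.
\end{equation}

\begin{prop}\label{prop:prank}
The \(p\)-rank of \(\kappa\) is at most \(d(K)\).
\end{prop}

\begin{proof}
Let \(u_1,\dots,u_m\in V^\times\) have \(p\)-independent residue classes. We must show
that \(m\leq d(K)\). Since \(v(K^\times)\) is dense, we may multiply the \(u_j\) by
\(p\)-th powers of units of \(V\) so that \(u_j=(u_{j,i})_i\) with \(u_{j,i}\in\OO_K\).

Let \(L^*=K^*(z_1,\dots,z_m)\), where \(z_j^p=u_j\). For the extension of \(V\) to
\(L^*\), the residue classes of the \(p^m\) monomials \(z^I\) are linearly independent
over \(\kappa\). Hence \([L^*:K^*]=p^m\), and the valuation ring of \(L^*\) above \(V\)
is
\begin{equation}\label{eq:free}
  \bigoplus_IV z^I.
\end{equation}
For \(\UU\)-almost all \(i\), the algebra
\(L_i=K[Z_1,\dots,Z_m]/(Z_j^p-u_{j,i})_j\) is thus a field, and \(L^*\) is the
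ultraproduct of the \(L_i\). As \(V\) is Henselian, the ring~\eqref{eq:free} consists of
the elements \((x_i)\) with \(\lim_\UU v(x_i)\geq0\).

Fix \(\varpi\in K\) with \(0<v(\varpi)<1/2\), and let
\[
  A_i=\OO_K[Z_1,\dots,Z_m]/(Z_j^p-u_{j,i})_j\subset\OO_{L_i}.
\]
We have \(\varpi\OO_{L_i}\subset A_i\) for almost all \(i\). Otherwise, for almost all
\(i\), we could choose \(x_i\in\OO_{L_i}\) having a coordinate of valuation less than
\(-v(\varpi)\) in the basis \((Z^I)\). The element \((x_i)\) would then not belong
to~\eqref{eq:free}, a contradiction.

Fix such an index \(i\), and write \(L=L_i\) and \(A=A_i\). The partial derivatives with
respect to the \(Z_j\) induce \(\OO_K\)-derivations \(\partial_j\colon A\to\OO_L/p\). We
define
\[
  D_j\colon\OO_L\longrightarrow\OO_L/p,\qquad D_j(x)=\varpi\,\partial_j(\varpi x).
\]
Applying \(\partial_j\) to the identity
\(\varpi\cdot(\varpi xy)=(\varpi x)(\varpi y)\) in \(A\) shows that
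\(D_j(xy)=xD_j(y)+yD_j(x)\). So \(D_j\) is an \(\OO_K\)-derivation. Moreover,
\(D_j(Z_j)=\varpi^2\), and \(D_j(Z_l)=0\) for \(l\neq j\). The submodule of
\(\Omega_{\OO_L/\OO_K}/p\) generated by \(\mathrm{d}Z_1,\dots,\mathrm{d}Z_m\) therefore
surjects onto \((\varpi^2\OO_L/p\OO_L)^m\). This is a direct sum of \(m\) non-zero cyclic
modules over a local ring, so it cannot be generated by fewer than \(m\) elements. Thus
\(m\leq d(K)\).
\end{proof}

\begin{prop}\label{prop:span}
If \(u_1,\dots,u_m\in V\) lift a \(p\)-basis of \(\kappa\), then every \(a\in V\) is
congruent modulo \(pV\) to an element \(\sum_Ix_I^pu^I\) with \(x_I\in V\).
\end{prop}

\begin{proof}
Let \(\rho\in[0,1]\) be the supremum of the numbers
\[
  \min\Bigl(1,\;w\bigl(a-\textstyle\sum_Ix_I^pu^I\bigr)\Bigr),\qquad x_I\in V.
\]
For a real number \(r\), the condition \(w(x)\geq r\) is a countable conjunction of
first-order conditions in the valued field \(K^*\). Indeed, it says that \(x^N/p^{N'}\)
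lies in the ultrapower of \(\OO_K\) for all integers \(N>0\) and \(N'\) with \(N'/N<r\).
By \(\aleph_1\)-saturation, the supremum is attained by some family \((x_I)\).

Suppose that \(\rho<1\). By~\eqref{eq:divisible}, we can write
\[
  a-\sum_Ix_I^pu^I=y^pb,\qquad y\in V,\quad b\in V^\times,\quad w(y^p)=\rho.
\]
Choose \(b_I\in V\) such that \(w(b-\sum_Ib_I^pu^I)>0\). Then
\[
  a-\sum_I(x_I+yb_I)^pu^I\equiv y^p\Bigl(b-\sum_Ib_I^pu^I\Bigr)\pmod{pV}.
\]
The value of \(w\) on the left-hand side is thus greater than \(\rho\), which is absurd.
Hence \(\rho=1\).
\end{proof}

\subsection{Valuations of rank one}

For odd \(p\), the following statement is Theorem~\ref{theo:B}.

\begin{theo}\label{theo:general}
Let \(K\) be a Henselian valued field of rank one and mixed characteristic, with
\(d(K)\) finite. Let \(q\geq c\), and set \(r=\max(0,d(K)+c-q)\). Then
\[
  \ind(\alpha)\mid\per(\alpha)^r\qquad\text{for all }\alpha\in\HH^q(K).
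\]
\end{theo}

\begin{proof}
By Lemma~\ref{lemm:index} and Lemma~\ref{lemm:width}~i), we may assume that \(K\) is
\(p\)-special. It suffices to prove that each \(\beta\in\HH^q(K,\Z/p)\) vanishes over an
extension of degree dividing \(p^r\). Indeed, if \(\alpha\) has period \(p^e>1\), then
by~\eqref{eq:torsion} the class \(p^{e-1}\alpha\) vanishes over such an extension \(L\).
The period of \(\alpha_L\) divides \(p^{e-1}\), and \(d(L)\leq d(K)\), so induction on
\(e\) applies.

We use the notation of \S\ref{subsec:ultra}. Let \(u_1,\dots,u_m\in V\) lift a
\(p\)-basis of \(\kappa\). By Proposition~\ref{prop:prank}, we have \(m\leq d(K)\). We set
\[
  s=\min(m,q-c),\qquad F=K^*\bigl(u_{s+1}^{1/p},\dots,u_m^{1/p}\bigr),
\]
and we equip \(F\) with the valuation ring \(\OO_F\) lying above \(V\). The degree
\([F:K^*]=p^{m-s}\) divides \(p^r\). The field \(F\) is Henselian and \(p\)-special. Its
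residue field is \(\kappa(\bar u_{s+1}^{1/p},\dots,\bar u_m^{1/p})\), in which
\(\bar u_1,\dots,\bar u_s\) are \(p\)-independent. Let \(R_s\subset\OO_F\) be the ring
which Definition~\ref{defi:R} attaches to \(u_1,\dots,u_s\).

Proposition~\ref{prop:span} shows that \(V\subset R_s\). By~\eqref{eq:divisible}, it
follows that
\[
  (K^*)^\times\subset(F^\times)^p\cdot R_s^\times.
\]
Since \(q\geq s+c\), Theorems~\ref{theo:BK} and~\ref{theo:vanishing} imply that
\(\beta_F=0\).

It remains to return to \(K\). Write \(F=K^*[T]/(g)\), with \(g\) monic. \'Etale
cohomology commutes with filtered colimits of rings. So there is a finitely generated
\(K\)-subalgebra \(A\subset K^*\), containing the coefficients of \(g\) and the inverse
of its discriminant, such that \(\beta\) vanishes over \(A[T]/(g)\). By {\L}o\'s's
theorem, applied to a finite presentation of \(A\), there is a homomorphism of
\(K\)-algebras \(A\to K\). By specialisation, \(\beta\) vanishes over an \'etale
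\(K\)-algebra of dimension \(p^{m-s}\). Any field factor of this algebra splits
\(\beta\). Its degree is at most \(p^r\), and it is a power of \(p\) because \(K\) is
\(p\)-special.
\end{proof}

\begin{coro}\label{coro:berkovich}
Assume \(p\) is odd. Let \(C\) be an algebraically closed complete non-Archimedean field
of mixed characteristic, and let \(X\) be a variety of dimension \(d\) over \(C\). Let
\(\mathcal{H}(x)\) be the completed residue field of an arbitrary point \(x\) of the
Berkovich analytification of \(X\). For all \(q\geq2\) and
\(\alpha\in\HH^q(\mathcal{H}(x))\), we have
\[
  \ind(\alpha)\mid\per(\alpha)^{\max(0,\,d+2-q)}.
\]
\end{coro}

\begin{proof}
The field \(\mathcal{H}(x)\) is the completion of an extension of \(C\) of transcendence
degree at most \(d\). We apply Lemma~\ref{lemm:width}~iii) and
Theorem~\ref{theo:general}.
\end{proof}

\subsection{Optimality}

The classes below are higher-degree versions of the products of cyclic algebras which
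are commonly used to bound Brauer dimensions from below, as in~\cite{BH,Chipchakov}.

\begin{prop}\label{prop:sharp}
Let \(p\) be any prime, let \(n\geq 0\), and let \(2\leq q\leq n+2\). There exist a
complete discretely valued field \(K\) of mixed characteristic, with residue field of
\(p\)-rank \(n\), and a class in \(\HH^q(K)\) of period \(p\) whose index is divisible by
\(p^{n+3-q}\).
\end{prop}

\begin{proof}
Let \(k_0\) be the perfect closure of \(\Fp(T)\), so that \(\HH^1(k_0,\Z/p)\) is
infinite. Let \(K\) be the field of fractions of a Cohen ring of
\(k_0((T_1))\cdots((T_n))\). This residue field has \(p\)-rank \(n\).

Let \(L\) be a finite extension of \(K\). Taking residue fields \(n+1\) times leads from
\(L\), through complete discretely valued fields, to a finite extension \(l_0\) of
\(k_0\). The composite \(v_L\) of these \(n+1\) valuations is Henselian, with residue
field \(l_0\) and value group \(\Gamma_L\) free of rank \(n+1\). The formula \(ef=\)
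degree at each step gives
\begin{equation}\label{eq:ef}
  [L:K]=[\Gamma_L:\Gamma_K]\cdot[l_0:k_0].
\end{equation}

Let \(\chi\in\HH^1(l_0,\Z/p)\), viewed as an unramified character of \(L\), and let
\(u\) be a unit for \(v_L\). As \(l_0\) is perfect, \(u\) is the product of a \(p\)-th
power and a principal unit. By Hensel's lemma, \(u\) is therefore a norm from the
extension cut out by \(\chi\), so \(\chi\cdot\{u\}=0\). Together with the relation
\(\{a,a\}=\{a,-1\}\), this shows that there is a well-defined homomorphism
\[
\begin{aligned}
  \theta_L\colon\HH^1(l_0,\Z/p)\otimes\textstyle\bigwedge^{q-1}(\Gamma_L/p)
    &\longrightarrow\HH^q_p(L)\subset\HH^q(L),\\
  \chi\otimes v_L(a_1)\wedge\dots\wedge v_L(a_{q-1})
    &\longmapsto\chi\cdot\{a_1,\dots,a_{q-1}\},
\end{aligned}
\]
compatible with restriction from \(K\) to \(L\). The values of lifts of uniformisers of
the \(n+1\) successive fields form a basis of \(\Gamma_L\). Writing \(\theta_L\) in this
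basis and applying Theorem~\ref{theo:Kato} to each of these fields, we see that
\(\theta_L\) is injective.

Choose a basis \((e_J)\) of \(\bigwedge^{q-1}(\Gamma_K/p)\), which is non-zero because
\(q-1\leq n+1\). Choose linearly independent characters \(\chi_J\in\HH^1(k_0,\Z/p)\). The
class
\[
  \alpha=\theta_K\Bigl(\sum_J\chi_J\otimes e_J\Bigr)
\]
has period \(p\). Suppose that it vanishes over \(L\), and let \(h\) be the rank of the
map \(\Gamma_K/p\to\Gamma_L/p\). The cokernel of this map is a quotient of
\(\Gamma_L/\Gamma_K\), so
\begin{equation}\label{eq:e}
  p^{n+1-h}\mid[\Gamma_L:\Gamma_K].
\end{equation}
The images of the \(e_J\) span a subspace of dimension \(\binom{h}{q-1}\) in
\(\bigwedge^{q-1}(\Gamma_L/p)\). For each linear form \(\lambda\) on this subspace, the
character \(\sum_J\lambda(e_J)\chi_J\) vanishes over \(l_0\), by the injectivity of
\(\theta_L\). These characters form a subspace of dimension \(\binom{h}{q-1}\) of
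\(\HH^1(k_0,\Z/p)\), and \(l_0\) contains the extension which they cut out. Hence
\begin{equation}\label{eq:f}
  p^{\binom{h}{q-1}}\mid[l_0:k_0].
\end{equation}
Since \(q\geq 2\), we have \(\binom{h}{q-1}\geq h-q+2\) for all \(h\geq0\).
By~\eqref{eq:ef}, \eqref{eq:e} and~\eqref{eq:f}, the degree \([L:K]\) is divisible by
\(p^{n+3-q}\).
\end{proof}

For odd \(p\), Theorem~\ref{theo:discrete} shows that this class has index exactly
\(p^{n+3-q}\), which proves part ii) of Theorem~\ref{theo:A}. In view of
Lemma~\ref{lemm:width}~ii), the exponent of Theorem~\ref{theo:B} cannot be lowered in
general either.

\begin{rema}
For \(p=2\) and \(3\leq q\leq n+2\), Theorem~\ref{theo:discrete} and
Proposition~\ref{prop:sharp} show that the optimal exponent for discretely valued fields
is \(n+3-q\) or \(n+4-q\). We do not know which. The parity of \(p\) enters the proof
only through Lemma~\ref{lemm:units}: an element of \(1+4\OO_F\) need not be a square, so
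a third entry in \(R_0^\times\) is needed to make a symbol vanish.
\end{rema}

\end{document}
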